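\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HH}{\mathbb H}
\newcommand{\PSL}{\mathrm{PSL}_2\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Stab}{\operatorname{Stab}}
\renewcommand{\labelenumi}{{\rm(\theenumi)}}

\begin{document}

\title[The density theorem with parameters]{End invariants, strong convergence and the density theorem with parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every compact hyperbolisable $3$-manifold, with compressible boundary or not, strong convergence of Kleinian groups is equivalent to convergence of their end invariants. We deduce a version of the Bers-Sullivan-Thurston density theorem with parameters. For any finitely generated non-elementary Kleinian group, the whole deformation space, with the strong topology, can be pushed instantly into the minimally parabolic, geometrically finite locus by a single homotopy.
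\end{abstract}

\maketitle

\section{Introduction}

A Kleinian group is called minimally parabolic when each of its parabolic elements lies in an abelian subgroup of rank $2$. For a finitely generated non-elementary Kleinian group $G$, let $AH(G)$ be the space of conjugacy classes of discrete faithful representations of $G$ into $\PSL$, with the algebraic topology. Let $GF(G)$ consist of those which are geometrically finite and minimally parabolic. Bers, Sullivan and Thurston conjectured that $GF(G)$ is dense in $AH(G)$. After work of Bromberg \cite{Br}, Brock-Bromberg \cite{BB} and Brock-Canary-Minsky \cite{BCM} on freely indecomposable groups, this was proved by Ohshika \cite{Oh} and by Namazi-Souto \cite{NS}. Both proofs realise prescribed end invariants by the algebraic limit of one specially chosen sequence, and then appeal to the tameness theorem and the ending lamination theorem. Namazi-Souto also showed that every finitely generated Kleinian group is a strong limit of geometrically finite ones \cite[Corollary 12.3]{NS}. Recall that convergence is strong when it is both algebraic and geometric, with the same limit.

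These theorems do not say which sequences converge to a given group, nor whether the approximating groups can be chosen to vary continuously with their limit. The natural setting for both questions is the space $SH(G)$, which is the set $AH(G)$ with the strong topology. For manifolds with incompressible boundary, Anderson-Lecuire \cite{AL} proved that end invariants give coordinates on this space, confirming a picture of Thurston, and deduced that it is locally connected. When the boundary is compressible, Dular \cite{Du} recently gave the corresponding coordinates on the geometrically finite part. There is also a criterion of Kim-Lecuire-Ohshika \cite{KLO} for the existence of algebraically convergent subsequences. As far as we know, the case where compressible boundary and degenerate ends occur together has remained open. This was also the hardest case of the density conjecture.

We settle this case, and obtain the following form of the density theorem. To our knowledge it is new even for surface groups.

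\begin{theorem}\label{density}
Let $G$ be a finitely generated non-elementary Kleinian group, possibly with torsion. Then there is a continuous map $H\colon SH(G)\times[0,1]\to SH(G)$ such that $H(\rho,0)=\rho$, and $H(\rho,t)\in GF(G)$ for every $\rho$ and every $t>0$.
\end{theorem}

For a compact oriented hyperbolisable $3$-manifold $M$ with fundamental group $G$, let $SH(M)\subset SH(G)$ consist of the representations induced by orientation-preserving homeomorphisms from $\Int M$ to the quotient manifold. Let $\Mod_0(M)$ be the group of isotopy classes of orientation-preserving homeomorphisms of $M$ homotopic to the identity.

\begin{corollary}\label{cor}
Every point of $SH(G)$ is the endpoint of a path which otherwise lies in $GF(G)$. The space $SH(G)$ is locally contractible, and the inclusion of $GF(G)$ is a homotopy equivalence. If $G$ is torsion-free, the components of $SH(G)$ are the spaces $SH(M)$. Each is aspherical with fundamental group $\Mod_0(M)$, and is contractible when $\partial M$ is incompressible.
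\end{corollary}

The strong topology cannot be replaced by the algebraic one in Theorem \ref{density}. Since $GF(G)$ is an open subset of $AH(G)$ and a manifold, such a homotopy would make $AH(G)$ locally connected. This is false for closed surface groups by Magid \cite{Mag}, following Bromberg \cite{BrL}.

Theorem \ref{density} is derived from our main theorem. An end invariant $\nu$ on $M$ consists of a parabolic locus together with a hyperbolic structure or an ending lamination on each complementary piece. It determines a point $\rho_\nu\in SH(M)$. We say that $\nu_i$ converges to $\nu$ when the hyperbolic structures converge on the pieces of the first kind, and the subsurface projections converge to the ending laminations on the pieces of the second kind. Precise definitions are given in \S\ref{prelim}.

\begin{theorem}\label{main}
Let $M$ be a compact oriented hyperbolisable $3$-manifold with non-abelian fundamental group $G$, and let $\nu$ be an end invariant on $M$.
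\begin{enumerate}
\item If end invariants $\nu_i$ on $M$ converge to $\nu$, then $\rho_{\nu_i}$ converges strongly to $\rho_\nu$.
\item If $\rho_i\in SH(G)$ converges strongly to $\rho_\nu$, then for large $i$ we have $\rho_i=\rho_{\nu_i}$, where the $\nu_i$ are end invariants on $M$ converging to $\nu$.
\end{enumerate}
\end{theorem}

Thus the single sequence in the main theorem of \cite{Oh} can be replaced by any sequence whose end invariants converge, the convergence is strong, and no other sequence converges strongly to the same limit. We use the results of \cite{Oh} and \cite{NS} as input, so we do not give a new proof of the density conjecture.

The argument runs as follows. Near a given $\rho_\nu$, Canary's branched covering \cite{CaE} makes the boundary incompressible in a uniform way, at the price of variable curvature. The model manifold is then unavailable, and in \S\ref{surfaces} we prove directly what we need about surface groups in negative curvature. In \S\ref{cores} we show that a standard compact core stays standard in all nearby manifolds, which gives local coordinates. Part (2) is proved in \S\ref{invariants} by sweeping out a degenerate end. Part (1) is proved in \S\ref{groups} without any compactness theorem. We join a given sequence to a convergent one by paths constructed in \S\ref{paths}, and stop each path at a small fixed distance from $\rho_\nu$. Only countably many groups can arise as limits of the stopping points, whereas the distance can be chosen in uncountably many ways.

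\section{Preliminaries}\label{prelim}

Until \S\ref{proofs}, the group $G$ is torsion-free. For $\rho\in AH(G)$ we write $N_\rho=\HH^3/\rho(G)$, and denote the limit set and the domain of discontinuity by $\Lambda(\rho)$ and $\Omega(\rho)$.

\begin{lemma}\label{metric}
The space $SH(G)$ embeds in a Euclidean space. For the induced metric $d$, every bounded sequence has an algebraically convergent subsequence.
\end{lemma}

\begin{proof}
The space $AH(G)$ is closed in the affine character variety. Fix generators $g_j$, let $x_\rho$ be the unique minimum point of $\sum_j\cosh d(x,\rho(g_j)x)$, and put
\[\Pi(\rho)=\sum_{g\in G}e^{-3d(x_\rho,\rho(g)x_\rho)}.\]
Suppose that $\rho_i\to\rho$ algebraically, with geometric limit $\Gamma_\infty\supset\rho(G)$. The orbits of the points $x_{\rho_i}$ are uniformly separated, so the tails of the series are uniformly small. Hence $\Pi(\rho_i)$ tends to the same series for $\Gamma_\infty$, which equals $\Pi(\rho)$ only if $\Gamma_\infty=\rho(G)$. So the character and $\Pi$ together give the embedding.
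\end{proof}

By a \emph{curve} on a surface we mean an isotopy class of essential simple closed curves. Let $\Sigma$ be an essential subsurface other than an annulus or a pair of pants. Its curve graph is Gromov hyperbolic \cite{MM1}, and the boundary is the space $\EL(\Sigma)$ of supports of arational measured laminations. Curves $w_n$ converge to $\lambda\in\EL(\Sigma)$ exactly when all their projective limits are supported on $\lambda$ \cite{Kl}. We denote the subsurface projection by $\pi_\Sigma$. The projection of a hyperbolic structure is that of a Bers pants decomposition. We use two facts.
\begin{itemize}
\item Any two pants decompositions are joined by a path in the pants graph whose projection stays within a bounded distance of a geodesic joining the projections of its endpoints (\cite{MM2}, \cite[\S5]{MiC}).
\item The same holds for the projection of a Teichm\"uller geodesic \cite{Ra}.
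\end{itemize}

Let $M$ be as in Theorem \ref{main}, and let $S$ be the union of its non-torus boundary components. If $S$ is empty, then $SH(M)$ is an isolated point of $GF(G)$, so we assume that it is not. The Ahlfors-Bers map
\[q\colon\T(S)\longrightarrow SH(M)\cap GF(G)\]
is a covering with group $\Mod_0(M)$; see \cite{CMc}.

An \emph{end invariant} $\nu$ on $M$ consists of the following data. First, there is a multicurve $P\subset S$ such that $(M,\bar P)$ is a pared manifold, where $\bar P$ is the union of a regular neighbourhood of $P$ and the boundary tori. The components of $S\setminus P$ are called \emph{pieces}. Each piece carries either a hyperbolic structure of finite area, and is then called \emph{finite}, or an arational lamination in its Masur domain, and is then called \emph{degenerate}. If $(M,\bar P)$ is an $I$-bundle without finite pieces, we require that the two laminations are not homotopic in the product case, and that the lamination is not lifted from the base in the twisted case. Points of $\T(S)$ are end invariants with $P=\emptyset$.

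The next statement collects the tameness theorem \cite{Ag,CG}, the ending lamination theorem \cite{MiC,BCM,BoE}, and Theorem 1.2 and Definition 3.1 of \cite{Oh}.

\begin{theorem}\label{classification}
For every $\nu$ there is a unique $\rho_\nu\in SH(M)$ whose quotient has the end invariant $\nu$ under an orientation-preserving identification with $\Int M$ inducing $\rho_\nu$. Every point of $SH(M)$ arises in this way. Moreover, there are $X_i\in\T(S)$, on which the length of $P$ tends to $0$ and the structures on the finite pieces converge to the given ones, such that $q(X_i)$ converges algebraically to $\rho_\nu$ or to its complex conjugate.
\end{theorem}

We allow the complex conjugate only to avoid keeping track of orientations in \cite{Oh}. The identification can be chosen so that the end facing a piece $\Sigma$ is the part $\Sigma\times[0,\infty)$ of a collar. If $\Sigma$ is degenerate, then any curves on $\Sigma$ which are homotopic in this end to loops of bounded length leaving every compact set converge to its lamination \cite{CaE}.

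\begin{theorem}[Namazi-Souto]\label{NS}
Let $\rho'\in AH(G)$ make $\bar P$ parabolic. Let $(M',P')$ be a relative compact core of the non-cuspidal part of $N_{\rho'}$ with product complement, and let $\psi\colon(M,\bar P)\to(M',P')$ induce $\rho'$. Suppose that the lamination $\lambda$ of a degenerate piece $\Sigma$ is a limit of curves of bounded $\rho'$-length. Then $\psi|\Sigma$ is homotopic, as a map of pairs, to a homeomorphism onto a component of $\partial M'\setminus P'$. This component faces a degenerate end whose ending lamination is the image of $\lambda$.
\end{theorem}

This is \cite[Theorem 1.4]{NS}, where the hypothesis is that $\lambda$ is not realised. Our hypothesis implies this one, because the lengths of curves converging to a realised arational lamination in the Masur domain tend to infinity; see \cite[Lemma 6.3]{Oh}.

We also use the following criterion. It is due to J\o rgensen-Marden \cite{JM} when $\Omega(\rho)\neq\emptyset$, and follows from tameness and \cite[Theorem 9.2]{CaC} otherwise.

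\begin{theorem}\label{criterion}
Suppose that $\rho_i\to\rho$ algebraically, and that every point of $\Omega(\rho)$ has a neighbourhood contained in $\Omega(\rho_i)$ for all large $i$. Then the convergence is strong.
\end{theorem}

For a curve $\gamma$ on $S$, we define $\ell_\nu(\gamma)$ to be $0$ if $\gamma\subset P$, its hyperbolic length if it is non-peripheral in a finite piece, and $\infty$ otherwise. We define $\pi_\Sigma(\nu)$ to be the lamination on $\Sigma$ if $\Sigma$ is a degenerate piece of $\nu$. Otherwise it is the projection of the union of $P$, the laminations of $\nu$, and Bers decompositions of the finite pieces.

\begin{definition}\label{conv}
We say that $\nu_i$ \emph{converges} to $\nu$ when
\begin{enumerate}
\item $\ell_{\nu_i}(\gamma)\to\ell_\nu(\gamma)$ for every curve $\gamma$ in a finite piece of $\nu$, including the boundary curves, and
\item $\pi_\Sigma(\nu_i)\to\lambda$ for every degenerate piece $(\Sigma,\lambda)$ of $\nu$.
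\end{enumerate}
\end{definition}

Nothing is required of a curve of $P$ which has degenerate pieces on both sides.

\section{Construction of paths in Teichm\"uller space}\label{paths}

\begin{lemma}\label{contraction}
Let $Q$ be a finite, possibly trivial, group of orientation-preserving mapping classes of $S$ fixing $\nu$.
\begin{enumerate}
\item There is a path $X^\nu_t$ $(t\geq1)$ in $\T(S)$, fixed pointwise by $Q$, which converges to $\nu$ and along which the length of $P$ tends to $0$.
\item There is a continuous $Q$-equivariant map $\Theta\colon\T(S)\times\T(S)\times[0,1]\to\T(S)$ such that $\Theta(X,X',\cdot)$ runs from $X$ to $X'$, and $\Theta(X_i,X_i',t_i)\to\nu$ whenever $X_i\to\nu$ and $X'_i\to\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a $Q$-invariant multicurve. Cut $X\in\T(S)$ along the geodesic $B$ and attach a flat half-infinite cylinder to each boundary curve. This gives a point $X_B\in\T(S\setminus B)$. By Mondello \cite{Mo}, the point $X_B$ and the boundary lengths are equivariant coordinates on the Teichm\"uller space of the cut surface, and they extend to boundary length zero. The possible gluings form an affine bundle, which has an equivariant section by averaging. We obtain $Q$-equivariant coordinates
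\[\T(S)\cong\T(S\setminus B)\times(0,\infty)^B\times\mathbb R^B.\]
A curve of bounded length in $X\setminus B$ has a collar of definite modulus, so it has bounded length in $X_B$. Hence, when $B$ is short, $X$ and $X_B$ have coarsely the same projection to any subsurface of $S\setminus B$.

For (1), take $B=P$, with all lengths $1/t$ and all twists $0$. On the finite pieces use the given structures. On the degenerate pieces follow the Teichm\"uller rays from a $Q$-invariant point \cite{Ke} in the direction of a $Q$-invariant measure on the laminations. The short curves along these rays converge to the laminations \cite{Kl}.

For (2), let $B$ consist of the curves of $P$ adjacent to a finite piece. Then $X_i\to\nu$ if and only if the lengths of $B$ tend to $0$, the $(X_i)_B$ converge to the given structures on the finite pieces, and their projections to the degenerate pieces converge to the laminations. Define $\Theta$ by the Teichm\"uller geodesic on each component of $S\setminus B$, and by linear interpolation of lengths and twists. The first two conditions are clearly preserved. The third is preserved by Rafi's theorem and the hyperbolicity of the curve graph.
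\end{proof}

Along $X^\nu_t$, the length of every curve $\gamma$ tends to $\ell_\nu(\gamma)$. Moreover, if $\Sigma$ is not a degenerate piece of $\nu$, then $\pi_\Sigma(X^\nu_t)$ is eventually within a uniform distance of $\pi_\Sigma(\nu)$. Indeed, $X^\nu_t$ has a pants decomposition of bounded length made of $P$, fixed curves in the finite pieces, and curves whose Hausdorff limits contain the laminations. This gives the following.

\begin{lemma}\label{diagonal}
Let $\nu$ and $\nu_i$ be end invariants. If $t_i$ grows fast enough, then $\nu_i\to\nu$ if and only if $X^{\nu_i}_{t_i}\to\nu$.
\end{lemma}

\section{Surface groups in negative curvature}\label{surfaces}

In this section $F$ is a closed oriented surface with a fixed hyperbolic metric $\sigma_0$, whose length function is $\ell_0$. The group $\Gamma=\pi_1(F)$ acts freely and discretely on a simply connected complete Riemannian $3$-manifold $\tilde Y$, whose curvature lies between a fixed negative constant and $-1$. We put $Y=\tilde Y/\Gamma$, and write $\ell_Y$ for translation length. Geodesic triangles, including ideal ones, are $\delta$-thin for a universal $\delta$, and the displacement $d(x,gx)$ is a convex function of $x$. We use the following standard consequences of comparison geometry.
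\begin{itemize}
\item[(a)] Given a lower bound for the injectivity radius at $o$, the number of elements moving $o$ at most $R$ is bounded in terms of $R$. Hence the injectivity radius is bounded below within distance $R$ of $\Gamma o$.
\item[(b)] If $g$ moves every point of a geodesic segment a bounded distance, then it moves the midpoint at most $\ell_Y(g)+o(1)$, as the length of the segment tends to infinity.
\item[(c)] The set $A(g)=\{x\mid d(x,gx)\leq\max(\epsilon,\ell_Y(g))\}$ is convex, and either is the axis of $g$ or lies over the $\epsilon$-thin part. The distance from $x$ to $A(g)$ is bounded in terms of $\epsilon$ and $d(x,gx)$.
\end{itemize}

\subsection{Pleated surfaces}
Let $Z\subset F$ be an essential subsurface, $V$ a multicurve in $Z$ containing $\partial Z$, and $\tau$ an ideal triangulation of $Z\setminus V$. Assign equivariantly to each lift of a curve of $V$ a fixed point of its stabiliser in $\partial\tilde Y$. Each lifted triangle of $\tau$ then spans an ideal triangle in $\tilde Y$. Reshetnyak's majorisation theorem, applied to approximating finite triangles, fills it with a $1$-Lipschitz image of an ideal triangle of $\HH^2$. This map is isometric on the sides, and matches horocycles with horospheres there.

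Glue these triangles. Going around a curve $g$ of $V$ shifts the horocycles by $\ell_Y(g)$. So the completion has a cusp there if $g$ is parabolic, and otherwise a boundary geodesic mapped isometrically onto the closed geodesic of $g$. Gluing along these geodesics, we get a hyperbolic structure $\sigma$ on $Z$, with nodes at the parabolic curves of $V$, and a $1$-Lipschitz map $f\colon(Z,\sigma)\to Y$. Its lift is isometric on the lifts of the loxodromic curves of $V$ and of the edges of $\tau$. We call $f$ a \emph{pleated surface realising} these curves and edges. For a pants decomposition $V$ of $F$, we denote by $f_V$ the one in which $\tau$ consists of the three seams of each pair of pants.

As in constant curvature, when $Z=F$ we have the following.
\begin{itemize}
\item[(d)] The $\epsilon$-thin part of $\sigma$ is mapped into that of $Y$. The components of the $\epsilon$-thick part have bounded diameter. They are mapped outside the $\epsilon'$-thin part of $Y$, for some $\epsilon'$ depending on $\epsilon$, because each of their points is the base of two non-commuting loops of bounded length.
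\end{itemize}

\subsection{Curves of bounded length}
Consider a sequence of actions as above, with equivariant maps $j_i\colon\tilde F\to\tilde Y_i$. We call it \emph{controlled} if the curvature and its derivatives are uniformly bounded, the $j_i$ are uniformly Lipschitz for $\sigma_0$, and the injectivity radius of $Y_i$ along $j_i(F)$ is uniformly bounded below. A subsequence then converges equivariantly to an action of the same kind on a manifold $\tilde Y_\infty$, with a map $j_\infty$. We abbreviate $\ell_{Y_i}$ to $\ell_i$.

For Kleinian surface groups, results of the following type are obtained from the model manifold in \cite{BBCM}. Our proof is a variant of Thurston's efficiency of pleated surfaces \cite{Th2}, in the way it is used by Minsky \cite{MiK}.

\begin{proposition}\label{bounded}
Take a convergent controlled sequence, a subsurface $\Sigma\subset F$ and $\lambda\in\EL(\Sigma)$. Suppose that there are curves $c_i$ on $F$ with $\ell_i(c_i)$ bounded and $\pi_\Sigma(c_i)\to\lambda$. Then $\ell_\infty(\partial\Sigma)=0$, and there are curves $w_n\to\lambda$ on $\Sigma$ with $\ell_\infty(w_n)$ bounded.
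\end{proposition}

\begin{lemma}\label{straight}
If the conclusion of Proposition \ref{bounded} fails, then $j_\infty$ maps the lifts of the leaves of $\lambda$ to uniform quasi-geodesics.
\end{lemma}

\begin{proof}
Take curves $v_n\to\lambda$ on $\Sigma$. By the relative core theorem \cite{Mc}, $Y_\infty$ has finitely many cusps, so we may assume that the $v_n$ are loxodromic. Let $(\Sigma,\sigma_n)\to Y_\infty$ be a pleated surface realising $v_n\cup\partial\Sigma$. Its boundary lengths do not depend on $n$, and $\ell_{\sigma_n}(v_n)=\ell_\infty(v_n)=O(\ell_0(v_n))$.

Suppose that a subsequence of $\sigma_n$ converges to a point $[\mu]$ of the Thurston boundary. Any limit of measured laminations of bounded $\sigma_n$-length has zero intersection number with $\mu$. Applied to $v_n/\ell_0(v_n)$, this shows that $\mu$ is supported on $\lambda$. Applied to $w_n/\ell_0(w_n)$, where $w_n$ is the shortest non-peripheral curve of $\sigma_n$, it shows that $w_n\to\lambda$. Also $\ell_\infty(w_n)\leq\ell_{\sigma_n}(w_n)$ is bounded.

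Suppose in addition that a boundary curve $\beta$ is loxodromic. Since the area of $\sigma_n$ is fixed, some $g_n\in\pi_1(\Sigma)\setminus\langle\beta\rangle$ moves a point of the $\sigma_n$-axis of $\beta$ a bounded distance. We may arrange that the image of this point lies in a fixed segment of the axis of $\beta$ in $\tilde Y_\infty$. By discreteness, $g_n=g$ is constant along a subsequence. A fixed non-peripheral element of $\langle\beta,g\rangle$ then has bounded $\sigma_n$-length. By the collar lemma it has bounded intersection number with $w_n$, which is impossible since it crosses $\lambda$. So $\ell_\infty(\partial\Sigma)=0$, and the conclusion of the proposition holds.

Therefore the $\sigma_n$ stay in a compact set. The points of $\tilde Y_\infty$ which two given non-commuting elements move a bounded distance form a bounded set. So, away from the cusps, the lifts of the pleated surfaces are at a uniformly bounded distance from $j_\infty$. They are isometric on the lifts of $v_n$. Hence $j_\infty$ maps the $\sigma_0$-geodesic lifts of $v_n$ to uniform quasi-geodesics, and this passes to the limit.
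\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Suppose that the conclusion fails. We shall show that $\ell_i(c_i)\to\infty$. Give $\Sigma$ geodesic boundary for $\sigma_0$, and homotope each arc of $c_i\cap\Sigma$ to a geodesic orthogonal to $\partial\Sigma$.

\smallskip
\emph{The arcs are long and straight.} Since $\pi_\Sigma(c_i)\to\lambda$, the lengths of these arcs tend to infinity, and their Hausdorff limits do not cross $\lambda$. A simple orthogonal arc meets the standard collar of $\partial\Sigma$ only in its end segments. So the limits consist of leaves of $\lambda$ and members of a finite family: the simple diagonals of the complementary regions, and the rays running orthogonally from $\partial\Sigma$ into their spikes.

Each infinite end of a member of this family is asymptotic to a leaf of $\lambda$. By Lemma \ref{straight}, $j_\infty$ maps it to a quasi-geodesic ray. The two ends of a diagonal go to different points of $\partial\tilde Y_\infty$, because $j_\infty$ is proper and equivariant. Hence all these lines and rays are mapped to uniform quasi-geodesics. By the local-to-global principle, for large $i$ the map $j_i$ sends the lifts of all our arcs to quasi-geodesics, with constants independent of $i$. If $c_i\subset\Sigma$, the same reasoning applies to $c_i$ itself and gives $\ell_i(c_i)\to\infty$. So we may assume that $c_i$ crosses $\partial\Sigma$.

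\smallskip
\emph{Consecutive arcs do not cancel.} Fix a large $i$; all bounds below are independent of it. A lift of $c_i$ passes through successive lifts $\Sigma_k$ $(k\in\mathbb Z)$ of $\Sigma$, entering through a line $\beta_k^-$ and leaving through a line $\beta_k^+$. Let $a_k$ be the common perpendicular of these lines. Let $x^-_k,x_k,x^+_k$ be the images under $j_i$ of its initial point, midpoint and endpoint. Let $\xi_k^\pm\in\partial\tilde Y_i$ be the fixed points assigned to $\beta^\pm_k$. Either $\beta_k^+=\beta_{k+1}^-$, or both lines bound a lift $Z_k$ of a component $Z$ of $F\setminus\Sigma$. In the second case the line $(\xi_k^+,\xi_{k+1}^-)$ comes from a simple arc in $Z$, so it lies on the lift of a pleated surface $(Z,\sigma)\to Y_i$.

Consider the geodesic polygon with vertices $x_k,x^+_k,\xi^+_k,\xi^-_{k+1},x^-_{k+1},x_{k+1}$. To the four sides
\[[x_k^+,\xi_k^+),\qquad(\xi_k^+,\xi_{k+1}^-),\qquad(\xi^-_{k+1},x^-_{k+1}],\qquad[x^-_{k+1},x_{k+1}]\]
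we associate the stabilisers $J$ of $\beta_k^+$, $Z_k$, $\beta_{k+1}^-$ and $\Sigma_{k+1}$ respectively. The second side is omitted if $\beta_k^+=\beta_{k+1}^-$. Let $o$ be the image under $j_i$ of a base point. We claim that for each of these sides $\alpha$ and each $R$,
\begin{equation}\label{cosets}
\{g\in\Gamma\mid d(go,\alpha)\leq R\}\ \text{ lies in a bounded number of cosets }Jg.
\end{equation}

Along the first side, the generator $\beta$ of $J$ has bounded displacement, by convexity. So $g^{-1}\beta g$ moves $o$ a bounded distance, and takes boundedly many values by (a). Each value determines a coset of the centraliser $J$. The third side is treated in the same way. The fourth is near $j_i(\Sigma_{k+1})$, which is covered by the $J$-translates of a set of bounded diameter, so (a) applies again. For the second, the points of $(Z,\sigma)$ whose lifts are mapped within $R$ of $\Gamma o$ are uniformly thick, by (a). Since the area and the boundary lengths of $Z$ are bounded, these points are covered by boundedly many unit balls. Each ball accounts for boundedly many cosets by (a). This proves \eqref{cosets}.

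In each case $J\cap\Stab(\Sigma_k)\subset\Stab(\beta_k^+)$, as one sees in the tree dual to the lifts of $\partial\Sigma$. For $p\in a_k$, choose $g_p\in\Gamma$ carrying a fixed lift of $\Sigma$ to $\Sigma_k$, with $g_p^{-1}p$ in a fixed compact set. If $g_p$ and $g_{p'}$ lie in the same coset $Jg$, then $g_pg_{p'}^{-1}$ preserves $\beta_k^+$ and moves $p'$ close to $p$. So the distances from $p$ and $p'$ to $\beta_k^+$ differ by a bounded amount. As $a_k$ is perpendicular to $\beta^+_k$, the distance from $p$ to $p'$ is bounded.

By \eqref{cosets}, therefore, the points of $[x_k,x_k^+]$ lying within $4\delta$ of the four sides form a set of bounded measure. All other points of $[x_k,x_k^+]$ are within $4\delta$ of the remaining side $[x_k,x_{k+1}]$. Hence $[x_k,x_{k+1}]$ passes within a bounded distance of $x_k^+$. By symmetry, $[x_{k-1},x_k]$ passes within a bounded distance of $x_k^-$.

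The point $x_k$ is near $[x_k^-,x_k^+]$, and its distances from $x_k^\pm$ tend to infinity with $i$, uniformly in $k$. So the Gromov products $(x_{k-1}|x_{k+1})_{x_k}$ are bounded, while the distances $d(x_k,x_{k+1})$ tend to infinity. Consequently $d(x_0,x_k)\geq kT_i$ for all $k>0$, with $T_i\to\infty$. Since $c_i$ shifts the sequence $(x_k)$, we get $\ell_i(c_i)\geq T_i$, a contradiction.
\end{proof}

\subsection{Sweeping out}
The next lemma is a coarse version of the interpolation of surfaces in Canary \cite{CaC}.

\begin{lemma}\label{sweep}
There is a constant $D$, and for all $K,L,\eta>0$ a constant $D'$, with the following property. Let $f,f'\colon F\to Y$ induce the identity on $\Gamma$, and be $K$-Lipschitz for hyperbolic metrics in which the pants decompositions $V$ and $V'$, respectively, have length at most $L$. Let $y\in Y$ have injectivity radius at least $\eta$, and distance more than $D'$ from both images. Suppose that $f$ and $f'$ are not homotopic in $Y\setminus\{y\}$. Then every path from $V$ to $V'$ in the pants graph has a vertex $W$ such that $f_W$ passes within $D$ of $y$.
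\end{lemma}

\begin{proof}
Given a pants decomposition $W$, cut $F$ into annuli around its curves and hexagons, two for each pair of pants. For a lifted hexagon $h$, let $R(h)$ be the union of the three sets $A(g)$ belonging to the adjacent lifted annuli, and of the three leaves of $f_W$ joining their fixed points. It projects into the union of the image of $f_W$ and the $\epsilon$-thin part. It is a chain of six convex sets, so it is quasi-convex with a constant independent of $\epsilon$.

Call a map $F\to Y$ \emph{adapted} to $W$ if its lift sends each lifted annulus into the corresponding $A(g)$, sends the other three sides of each hexagon to geodesic segments, and fills the hexagon by a geodesic cone. Then $h$ is mapped near $R(h)$. Any two such decompositions of $F$ are isotopic. So any two maps adapted to $W$ are homotopic, by an isotopy and a geodesic homotopy, within a bounded distance of the projections of the sets $R(h)$.

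Now let $W$ and $W'$ differ by an elementary move. They share a curve, and we can choose their decompositions so that the pair is one of finitely many up to homeomorphism. Each point of $\tilde F$ is then joined to some lift of the shared curve by a chain of boundedly many $W$-hexagons, and to the same lift by a chain of boundedly many $W'$-hexagons. The union of the corresponding sets $R(h)$ is uniformly quasi-convex. So the geodesic homotopy between adapted maps for $W$ and $W'$ stays near the sets $R(h)$ of $W$ and $W'$.

Let $D$ exceed these bounds, none of which depends on $\epsilon$. Using (a), choose $\epsilon$ so that $y$ is farther than $D$ from the $\epsilon$-thin part. If no $f_W$ along the path comes within $D$ of $y$, then the adapted maps for $V$ and $V'$ are homotopic in $Y\setminus\{y\}$.

It remains to see that $f$ is at a bounded distance $D'$ from an adapted map, and likewise for $f'$. Take as annuli the $\epsilon/K$-thin collars of the short curves of $V$, and narrow annuli around the others. The hexagons then have bounded diameter. On the lifted annuli, compose $f$ with the nearest-point projection to $A(g)$, which moves points a bounded distance by (c). Extending this map over the hexagons gives the required adapted map.
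\end{proof}

\section{Compact cores of nearby manifolds}\label{cores}

From now on we fix $\nu$, and put $\rho=\rho_\nu$ and $N=N_\rho=\Int M$. A compact core is called \emph{standard} if its complement is a product. We identify the boundary of a standard core of $N$ with $\partial M$.

By Canary \cite[\S5]{CaE}, there are a standard core $C\subset N$ and a double covering $\hat C\to C$, branched over a link in $\Int C$ and trivial near $\partial C$, with the following properties. The boundary of $\hat C$ is incompressible, and $\hat C$ has a negatively curved metric which agrees near the boundary with the one pulled back from $N$. If $\partial M$ is incompressible, no covering is needed and the hats below can be ignored.

Let $\U$ be a small closed ball around $\rho$ in $SH(G)$. For $\rho'\in\U$ there is an embedding $\varphi_{\rho'}$ of a neighbourhood of $C$ into $N_{\rho'}$ which induces $\rho'$, depends continuously on $\rho'$, and is $C^\infty$-close to an isometry. Along a sequence converging strongly to $\rho$, these embeddings extend to larger and larger compact sets and tend to isometries. Put $C_{\rho'}=\varphi_{\rho'}(C)$, which is a compact core.

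Attach two copies of $N_{\rho'}\setminus C_{\rho'}$ to $\hat C$, and interpolate the metrics in a collar inside $\hat C$. If $\U$ is small, the resulting manifolds $\hat N_{\rho'}$ have uniformly pinched negative curvature. The projection to $N_{\rho'}$ is uniformly Lipschitz, and is a local isometry outside $\hat C$. The boundary of a compact core is incompressible in the complement of its interior. So each component of $\partial\hat C$ is $\pi_1$-injective in $\hat N_{\rho'}$.

For a component $F$ of $S$, choose one of its two copies in $\partial\hat C$, and let $Y^F_{\rho'}$ be the corresponding covering of $\hat N_{\rho'}$. Up to a fixed scale factor, which we suppress, every sequence in $\U$ gives a controlled sequence, where $j_i$ lifts the inclusion of $F$.

A compact core of a handlebody can be knotted. We show that this does not happen here.

\begin{proposition}\label{unknotted}
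If $\rho_i\to\rho$ strongly, then $C_{\rho_i}$ is standard for large $i$.
\end{proposition}

\begin{proof}
Write $C_i=C_{\rho_i}$. Take a standard core $M_i$ of $N_{\rho_i}$ containing $C_i$ in its interior, and put $W=M_i\setminus\Int C_i$. Each component of $W$ joins one component of $\partial C_i$ to one of $\partial M_i$. The manifold $W$ is irreducible, and $\partial C_i$ is incompressible in it. So is $\partial M_i$, since a compressing disc in $W$ would give a non-trivial free splitting of $G$ with $\pi_1(C_i)=G$ inside a factor. Hence both copies of $\partial M_i$ are $\pi_1$-injective in $\hat N_{\rho_i}$.

In the characteristic submanifold of $W$ \cite{JS,Jo}, let $\Phi\times I$ be the union of the product $I$-bundles, over surfaces of negative Euler characteristic, with $\Phi\times\{0\}\subset\partial C_i$ and $\Phi\times\{1\}\subset\partial M_i$.

We claim that for large $i$ no compressing disc of $M_i$ has boundary $m$ disjoint from $\Phi\times\{1\}$. Otherwise, lift $m$ to $\hat N_{\rho_i}$, where it is essential. A geodesic loop in its class cannot avoid $\hat C$, since it would project to a null-homotopic geodesic loop in $N_{\rho_i}$. As the injectivity radius is bounded below on $\hat C$, the curve $m$ is not parabolic, and its closed geodesic meets $\hat C$.

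Realise $m$ by a pleated surface for the component of $\partial M_i$ containing it. By (d), a point of $m$ mapped to $\hat C$ lies in a thick component $Z$ of bounded diameter. For large $i$, a neighbourhood of $C_i$ of bounded radius lies in the image of a fixed larger standard core of $N$, and this image deformation retracts to $C_i$. So $Z$ is homotopic into $\hat C$. Since $\partial\hat C$ is $\pi_1$-injective, $Z$ is homotopic in $W$ into $\partial C_i$. As $\pi_1(Z)$ is non-abelian, the enclosing property of the characteristic submanifold shows that $Z$ is homotopic in $\partial M_i$ into $\Phi\times\{1\}$. But $m$ is a geodesic passing through $Z$, so it crosses some closed curve of $Z$ essentially. This proves the claim.

It follows that no compressing disc of $C_i$ is disjoint from $\Phi\times\{0\}$. Indeed, such a disc would give a non-trivial action of $G$ on a tree with trivial edge stabilisers, in which the components of $\Phi$ are elliptic. Stallings' transversality argument would then produce a compressing disc of $M_i$ disjoint from $\Phi\times\{1\}$.

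Put $C^+=C_i\cup(\Phi\times I)$. Its frontier in $M_i$ is obtained from the complement of $\Phi\times\{0\}$ in $\partial C_i$ by adding collars. So it is incompressible on both sides. Since $\pi_1(C^+)$ maps onto $\pi_1(M_i)$, van Kampen's theorem shows that each component of $M_i\setminus C^+$ is homotopy equivalent to its frontier. Hence $W$ deformation retracts to $\partial C_i$, and is therefore a product.
\end{proof}

After shrinking $\U$, every $C_{\rho'}$ with $\rho'\in\U$ is standard. In particular $\U\subset SH(M)$. For $\rho'\in\U\cap GF(G)$, the product structure identifies the conformal boundary with $S$. This defines a continuous map
\[s\colon\U\cap GF(G)\longrightarrow\T(S),\qquad q\circ s=\mathrm{id}.\]
The component of $N_{\rho'}\setminus C_{\rho'}$ facing $F$ lifts homeomorphically to $Y^F_{\rho'}$, and we identify it with this lift.

\begin{lemma}\label{outer}
If $\U$ is small, there are $r$ and $K$ such that the following holds for all $\rho'\in\U\cap GF(G)$. The $r$-neighbourhood of the convex core contains $C_{\rho'}$ in its interior, and the nearest-point retraction from the conformal boundary onto the boundary of this neighbourhood is a $K$-Lipschitz homeomorphism.
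\end{lemma}

\begin{proof}
Normalise the representations so that the generators move a point $o$ a bounded distance, and the fixed points of some fixed loxodromic elements include three at definite visual distances as seen from $o$. The orbit of $o$ is then uniformly close to the convex hull, which gives $r$.

The moduli of round annuli in $\Omega(\rho')$ separating $\Lambda(\rho')$ are bounded. Indeed, an annulus of large modulus gives a long thin neck in the convex hull. The orbit of $o$ crosses the neck in bounded steps, so some orbit point is near its middle. Seen from there, the limit set lies in two small discs, contrary to the normalisation.

By \cite{BP}, the Poincar\'e metric is therefore uniformly comparable to the quasi-hyperbolic metric, and hence to Thurston's projective metric. The retraction is a $(\cosh r)$-Lipschitz homeomorphism for the latter \cite{EM}.
\end{proof}

We thus obtain a $K$-Lipschitz map from $(F,s(\rho'))$ to $Y^F_{\rho'}$ inducing the identity on $\pi_1(F)$. We call it the \emph{outer surface}.

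\section{Convergence of end invariants}\label{invariants}

\begin{proposition}\label{continuity}
If $\rho_i\in GF(G)$ converges strongly to $\rho$, then $s(\rho_i)\to\nu$.
\end{proposition}

Put $X_i=s(\rho_i)$ and $\varphi_i=\varphi_{\rho_i}$. By Bowditch \cite{BoI}, strong convergence implies that $\Lambda(\rho_i)\to\Lambda(\rho)$ in the Hausdorff topology. We treat the two kinds of pieces separately.

\subsection{Finite pieces}
Let $\gamma$ be a loop in a finite piece $(\Sigma,m)$, lifted to a path in $\Omega(\rho)$ from $z$ to $\rho(\gamma)z$. For large $i$ this path lies in $\Omega(\rho_i)$, and a small change makes it end at $\rho_i(\gamma)z$. Every compact subset of $\Omega(\rho)$ eventually lies in $\Omega(\rho_i)$. So by the Schwarz lemma the resulting loop on $X_i$ is longer than $\gamma$ by at most $o(1)$.

To find its homotopy class, push $\gamma$ slightly into $N$, keeping it outside the $(r+1)$-neighbourhood of the convex core. It is homotopic outside $\Int C$ to the corresponding loop on $\partial C$, and $\varphi_i$ carries this homotopy to $N_{\rho_i}$. There the pushed loop is homotopic to our loop on $X_i$ outside the $r$-neighbourhood of the convex core. So our loop is in the class of $\gamma$.

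We have shown that $\limsup\ell_{X_i}(\gamma)\leq\ell_m(\gamma)$ for every closed curve $\gamma$ in $\Sigma$, where peripheral curves have $\ell_m=0$. Hence the restrictions of the $X_i$ to $\Sigma$ subconverge to a structure of finite area in which no closed geodesic is longer than in $m$. Such a structure equals $m$ \cite[Theorem 3.1]{ThS}. This gives condition (1) of Definition \ref{conv}.

\subsection{Degenerate pieces}
Let $(\Sigma,\lambda)$ be a degenerate piece in a component $F$ of $S$. Let $E$ be the end of the non-cuspidal part of $N$ facing it, and put $Y_i=Y^F_{\rho_i}$. No level surface of $E$ lies in the thin part. So there are points $y_n\in E$, leaving every compact set, with injectivity radius at least some $2\eta>0$. Through $\varphi_i$, we regard any given compact part of $N$ beyond $F$ as a subset of $Y_i$ for large $i$. Let $D$ be the constant of Lemma \ref{sweep}.

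\begin{claim}\label{deep}
There are integers $I(n)$ with the following property. If $i_n\geq I(n)$, and the pleated surface $f_n=f_{V_n}$ in $Y_{i_n}$ passes within $D$ of $y_n$, then $\pi_\Sigma(V_n)\to\lambda$.
\end{claim}

\begin{proof}
Choose $\epsilon$ so small that the thin part of $N$ is far from $C$ and farther than $D$ from all the $y_n$. Let $\sigma_n$ be the metric of $f_n$. Remove from $(F,\sigma_n)$ the $\epsilon$-thin collars of those curves of $\partial\Sigma$ which have one. Let $Z_n$ be the remaining component that contains a point mapped within $D$ of $y_n$. It is a union of boundedly many thick components and thin collars.

We first locate $f_n(Z_n)$. Starting from $y_n$, perform alternately two operations in $N$: take a neighbourhood of a fixed large radius, and add all compact Margulis tubes that are met. After a fixed number of steps we get a compact set $K_n$. Only finitely many tubes meet a given compact set, so the $K_n$ leave every compact subset of $N$. They lie in $E$ and in a bounded neighbourhood of $E$ in the adjacent cusps. Choose $I(n)$ so large that the geometry near $K_n$ is reproduced almost isometrically in $Y_i$ for $i\geq I(n)$, and $\ell_i(\partial\Sigma)<1/n$.

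Now follow $Z_n$ from one thick component or collar to the next. The thick components have bounded diameter. A collar is mapped into a component of the thin part of $Y_{i_n}$. This component cannot come from a cusp adjacent to $E$, for then the core of the collar would be a curve of $\partial\Sigma$, and we removed those collars. So it comes from a compact tube of $N$; in particular $Z_n$ contains no node. It follows that $f_n(Z_n)\subset K_n$, and that $\pi_1(Z_n)$ is conjugate into $\pi_1(\Sigma)$ in $\pi_1(F)$. Since $Z_n$ is made of components of $F\setminus\partial\Sigma$, we get $Z_n=\Sigma$, and all curves of $\partial\Sigma$ are $\epsilon$-short in $\sigma_n$.

Let $w_n$ be the shortest non-peripheral curve in $Z_n$. Its image is a loop of bounded length far out in $E$, homotopic there to $w_n$. Hence $w_n\to\lambda$. We shall find $b_n\in\pi_\Sigma(V_n)$ with
\begin{equation}\label{intersection}
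i(b_n,w_n)=O(\ell_0(b_n)).
\end{equation}
Dividing by $\ell_0(b_n)\ell_0(w_n)$ then shows that every projective limit of $b_n$ is supported on $\lambda$, which proves the claim.

If a curve $b_n$ of $V_n$ is non-peripheral in $\Sigma$, then $\ell_{\sigma_n}(b_n)=\ell_{i_n}(b_n)=O(\ell_0(b_n))$, and \eqref{intersection} follows from the collar lemma.

Otherwise a curve of $V_n$ crosses $\partial\Sigma$. Let $a$ be one of its arcs in $Z_n$, and $a^\perp$ the corresponding $\sigma_0$-geodesic orthogonal to $\partial\Sigma$. A lift of $a$ runs between the collars of two lifts of boundary curves, with stabilisers $\langle\beta_1\rangle$ and $\langle\beta_2\rangle$. It is mapped isometrically onto a segment $[u_1,u_2]$. Let $z_1,z_2$ be the images under $j_{i_n}$ of the endpoints of the corresponding lift of $a^\perp$. Then $d(z_1,z_2)=O(\ell_0(a^\perp))$, and $\beta_k$ has bounded displacement along $[u_k,z_k]$.

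The part of $[u_1,u_2]$ within $2\delta$ of $[u_k,z_k]$ has bounded length. Otherwise, by (b), it would contain a point where the displacement of $\beta_k$ is arbitrarily small. But the thick points of $Z_n$ avoid the $\epsilon'$-thin part by (d), and the collars in $Z_n$ are mapped to other thin components. The rest of $[u_1,u_2]$ is within $2\delta$ of $[z_1,z_2]$. So $\ell_{\sigma_n}(a)=O(\ell_0(a^\perp))$, and $i(a,w_n)=O(\ell_0(a^\perp))$ by the collar lemma.

Let $b_n$ be the $\sigma_0$-longest non-peripheral boundary curve of the pair of pants determined by $a$ and $\partial\Sigma$. Then $i(b_n,w_n)\leq2i(a,w_n)$ and $\ell_0(a^\perp)=O(\ell_0(b_n))$. This gives \eqref{intersection}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{continuity}]
It remains to show that $\pi_\Sigma(X_i)\to\lambda$. We apply Lemma \ref{sweep} in $Y_i$. Let $f$ be the outer surface, with a Bers decomposition of $X_i$, and let $f'$ be the inclusion of $F\subset\partial\hat C$, with a fixed pants decomposition $V'$. The constants $K,L,\eta$, and hence $D'$, do not depend on $i$ or $n$.

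The boundary of the convex core of $N$ has finite area, so its part near the thick part of $N$ is compact. Hence for large $n$ the ball of radius $D'+1$ around $y_n$ lies in the convex core and is disjoint from $C$. For such $n$ and for large $i$, the point $y_n$ lies between the embedded surfaces $f'$ and $f$, at distance more than $D'$ from each. The two surfaces are therefore not homologous in $Y_i\setminus\{y_n\}$.

Join the two pants decompositions by a path whose projection stays near a geodesic from $\pi_\Sigma(V')$ to $\pi_\Sigma(X_i)$. By Lemma \ref{sweep}, it has a vertex whose pleated surface passes within $D$ of $y_n$. Let $n$ tend to infinity slowly with $i$. By Claim \ref{deep}, the geodesics from $\pi_\Sigma(V')$ to $\pi_\Sigma(X_i)$ pass within a bounded distance of points converging to $\lambda$. Hence $\pi_\Sigma(X_i)\to\lambda$.
\end{proof}

\section{Convergence of Kleinian groups}\label{groups}

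We begin with the finite pieces, for which a classical normal family argument suffices; compare \cite{Ab}.

\begin{lemma}\label{finite}
Suppose that $X_i\in\T(S)$ satisfies condition (1) of Definition \ref{conv}, and that $\rho_i=q(X_i)$ converges algebraically to $\rho'$. Then each finite piece $(\Sigma,m)$ is isometric to a component of $\Omega(\rho')/\rho'(G)$, by a map inducing the restriction of $\rho'$. Distinct pieces give distinct components. Every point lying over these components has a neighbourhood contained in $\Omega(\rho_i)$ for large $i$.
\end{lemma}

\begin{proof}
Let $u_i\colon\HH^2\to\Omega(\rho_i)$ be the equivariant holomorphic map uniformising the component of $X_i$ containing $\Sigma$. Normalise it so that the Fuchsian representations of $\pi_1(\Sigma)$ converge to that of $m$. The $u_i$ omit three points with distinct limits, so a subsequence converges to an equivariant holomorphic map $u$. The image of $\pi_1(\Sigma)$ in $G$ is non-abelian, since $\Sigma$ is a component of the conformal boundary of $N$. So $u$ is not constant. By Hurwitz's theorem, every point of its image has a neighbourhood in $\Omega(\rho_i)$ for large $i$. Such a neighbourhood contains no loxodromic fixed point of $\rho'$, and so lies in $\Omega(\rho')$.

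Suppose that $u(z)=\rho'(g)u'(z')$, where $u'$ belongs to a finite piece $\Sigma'$. By Hurwitz's theorem, $u_i(z_i)=\rho_i(g)u'_i(z')$ for some $z_i\to z$. So $z_i$ and $z'$ project to the same point of $X_i$. For large $i$ they project into the interiors of the geodesic subsurfaces $\Sigma$ and $\Sigma'$. Hence $\Sigma=\Sigma'$, and $z,z'$ project to the same point of $(\Sigma,m)$.

Thus $u$ induces a holomorphic embedding, and different pieces have disjoint images. No puncture is removable, because $\rho'$ is faithful and $P$ is essential in $M$. So the embedding is onto a component. The argument applies to every subsequence, which completes the proof.
\end{proof}

\begin{corollary}\label{start}
There is a sequence $X^0_i\to\nu$ in $\T(S)$ such that $q(X_i^0)\to\rho$ strongly and $s(q(X_i^0))=X_i^0$.
\end{corollary}

\begin{proof}
For the sequence in Theorem \ref{classification}, the components given by Lemma \ref{finite} exhaust the conformal boundary of the limit. So the convergence is strong by Theorem \ref{criterion}. Taking complex conjugates if necessary, we get $\rho_i\in GF(G)$ converging strongly to $\rho$. Put $X_i^0=s(\rho_i)$ and apply Proposition \ref{continuity}.
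\end{proof}

\begin{proposition}\label{countable}
There is a countable set $\mathcal L\subset SH(G)$ with the following property. Suppose that $\rho_i\in\U\cap GF(G)$ converges algebraically to $\rho'$, and that $s(\rho_i)\to\nu$. Then $\rho'\in\mathcal L$ and the convergence is strong.
\end{proposition}

\begin{proof}
Let $(\Sigma,\lambda)$ be a degenerate piece in a component $F$ of $S$. Choose a Bers curve $c_i$ of $s(\rho_i)$ with non-empty projection to $\Sigma$. Then $\pi_\Sigma(c_i)\to\lambda$, and the outer surface shows that $c_i$ has bounded length in $Y^F_{\rho_i}$. Pass to a subsequence and apply Proposition \ref{bounded}. Since the maps $Y^F_{\rho_i}\to N_{\rho_i}$ are uniformly Lipschitz, $\rho'$-lengths are bounded by a constant times $\ell_\infty$. So $\partial\Sigma$ is parabolic for $\rho'$, and $\lambda$ is a limit of curves of bounded $\rho'$-length. The boundaries of the finite pieces are parabolic by Lemma \ref{finite}. Hence $\rho'$ makes all of $\bar P$ parabolic.

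Let $\psi\colon(M,\bar P)\to(M',P')$ be as in Theorem \ref{NS}, and call the components of $\partial M'\setminus P'$ \emph{sides}. By that theorem and Lemma \ref{finite}, the restriction of $\psi$ to each piece is homotopic to a homeomorphism onto a side, carrying the given invariant to the invariant of the end facing that side.

We claim that every side occurs. The oriented pieces sum to zero in $H_2(M,\bar P)$, and this is the only relation among them. The same holds for the sides in $H_2(M',P')$. So all sides occur with the same total multiplicity, counted with signs. If some side does not occur, this multiplicity is zero, and two different pieces $\Sigma_1,\Sigma_2$ go to the same side. By Lemma \ref{finite} both are degenerate.

An ending lamination is well defined up to homeomorphisms of the side which are homotopic to the inclusion. So there is a homeomorphism $h\colon\Sigma_1\to\Sigma_2$ taking $\lambda_1$ to $\lambda_2$ and homotopic in $M$ to the inclusion. As $(M,\bar P)$ is pared, this can be taken to be a homotopy of pairs. Then $[\Sigma_1]=\pm[\Sigma_2]$ in $H_2(M,\bar P)$, so these are the only pieces. The homotopy is a map $\Sigma_1\times I\to M$ of degree $\pm1$. Hence $\pi_1(\Sigma_1)$ maps onto $G$, and $M$ is a product or a relative compression body with exterior boundary $\Sigma_1$. The second case would give $\chi(M)>\chi(\Sigma_1)$, whereas $2\chi(M)=\chi(\Sigma_1)+\chi(\Sigma_2)=2\chi(\Sigma_1)$. So $(M,\bar P)$ is a product in which $\lambda_1$ and $\lambda_2$ are homotopic. This is excluded by the definition of an end invariant, and the claim follows.

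In particular, every component of the conformal boundary of $N_{\rho'}$ comes from a finite piece. By Lemma \ref{finite} and Theorem \ref{criterion}, the convergence is strong.

Finally, there are countably many compact pared manifolds, and countably many ways, up to isotopy, of identifying their sides with pieces of $\nu$. By the ending lamination theorem there are countably many possibilities for $N_{\rho'}$. Each has countably many markings by $G$.
\end{proof}

\begin{proposition}\label{convergence}
If $X_i\in\T(S)$ converges to $\nu$, then $q(X_i)\to\rho$ strongly, and $s(q(X_i))=X_i$ for large $i$.
\end{proposition}

\begin{proof}
Put $X_i^t=\Theta(X_i^0,X_i,t)$, using Lemma \ref{contraction} and Corollary \ref{start}. Suppose that $q(X_i)$ does not converge strongly to $\rho$. Pass to a subsequence which stays away from $\rho$. Choose $\epsilon>0$ smaller than the radius of $\U$ and than all the distances $d(\rho,q(X_i))$, and different from the countably many distances from $\rho$ to points of $\mathcal L$.

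For large $i$, let $t_i$ be the first time at which $d(\rho,q(X_i^t))=\epsilon$, and put $\rho_i=q(X_i^{t_i})$. On $[0,t_i]$, the paths $X_i^t$ and $s(q(X_i^t))$ are lifts of the same path under the covering $q$, and they agree at $t=0$. Hence $s(\rho_i)=X_i^{t_i}$, which converges to $\nu$ by Lemma \ref{contraction}. By Lemma \ref{metric}, a subsequence of $\rho_i$ converges algebraically. By Proposition \ref{countable} it converges strongly to a point of $\mathcal L$. That point is at distance $\epsilon$ from $\rho$, a contradiction.

This proves the first assertion. Applying it to $X_i^{t_i}$ for arbitrary $t_i$, we see that the whole path $q(X_i^t)$ lies in $\U$ for large $i$. The second assertion follows from the uniqueness of lifts.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
(1) By Proposition \ref{convergence} applied to $\nu_i$, we have $q(X^{\nu_i}_t)\to\rho_{\nu_i}$ strongly as $t\to\infty$. Choose $t_i$ so large that $d(q(X_{t_i}^{\nu_i}),\rho_{\nu_i})<1/i$ and Lemma \ref{diagonal} applies. Then $X_{t_i}^{\nu_i}\to\nu$, so $q(X_{t_i}^{\nu_i})\to\rho_\nu$ by Proposition \ref{convergence}. Hence $\rho_{\nu_i}\to\rho_\nu$.

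(2) For large $i$, the point $\rho_i$ lies in the interior of $\U\subset SH(M)$, so $\rho_i=\rho_{\nu_i}$ for some $\nu_i$. For large $t$ the path $q(X_t^{\nu_i})$ lies in $\U$. Since $q$ is a covering, $s(q(X_t^{\nu_i}))=h_iX_t^{\nu_i}$ for an element $h_i\in\Mod_0(M)$ independent of $t$. Replace $\nu_i$ and its path by their images under $h_i$, which does not change $\rho_{\nu_i}$. With $t_i$ chosen as in (1), Proposition \ref{continuity} gives $X_{t_i}^{\nu_i}\to\nu$. Hence $\nu_i\to\nu$ by Lemma \ref{diagonal}.
\end{proof}

We now allow $G$ to have torsion.

\begin{lemma}\label{local}
The space $SH(G)$ embeds in a Euclidean space, and $GF(G)$ is dense in it. Every neighbourhood $U$ of a point contains a neighbourhood $U'$ such that the inclusion $U'\cap GF(G)\to U\cap GF(G)$ is null-homotopic.
\end{lemma}

\begin{proof}
Take a torsion-free normal subgroup $G_0$ of finite index, and put $Q=G/G_0$. This group acts on $SH(G_0)$. A non-elementary group has trivial centraliser in $\PSL$. So a point of $SH(G_0)$ extends to $G$ exactly when it is fixed by $Q$. The extension is unique, discrete and faithful, and depends continuously on the point. Since $G$ is a finite union of cosets of $G_0$, strong convergence for $G$ is equivalent to strong convergence for $G_0$. Thus $SH(G)$ is the fixed set of $Q$ in $SH(G_0)$, and $GF(G)$ is its intersection with $GF(G_0)$. The first assertion now follows from Lemma \ref{metric}.

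Let $\rho_\nu\in SH(G_0)$ be a fixed point. If it has finite covolume it is isolated, and there is nothing to prove. Otherwise $Q$ acts isometrically on $N=\Int M$. It therefore acts by mapping classes on $S$, fixing $\nu$, and $q$ is equivariant. The points $X^\nu_t$ of Lemma \ref{contraction} are fixed by $Q$. So $q(X_t^\nu)$ lies in $GF(G)$, and tends to $\rho_\nu$ by Proposition \ref{convergence}. This proves density.

Let $\rho_i\in GF(G)$ converge to $\rho_\nu$, and let $h\in Q$. By Proposition \ref{continuity}, $hs(\rho_i)\to h\nu=\nu$. Also $q(hs(\rho_i))=\rho_i$. So $hs(\rho_i)=s(\rho_i)$ for large $i$, by Proposition \ref{convergence}. Thus $s$ takes $Q$-fixed values on $U'\cap GF(G)$ when $U'$ is small. The formula
\[(\rho',\tau)\longmapsto q\bigl(\Theta(s(\rho'),X_t^\nu,\tau)\bigr)\]
then defines a null-homotopy of $U'\cap GF(G)$ within $GF(G)$. Its image lies in $U$ if $U'$ is small and $t$ is large. Otherwise, Proposition \ref{continuity} and Lemma \ref{contraction} would give a sequence converging to $\nu$ whose image under $q$ avoids $U$, contrary to Proposition \ref{convergence}.
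\end{proof}

The last step is an argument in general topology which goes back to Eilenberg-Wilder \cite{EW}.

\begin{proof}[Proof of Theorem \ref{density}]
Write $Z=SH(G)$ and $Z_0=GF(G)$. Since $Z$ is finite-dimensional, $Z\times(0,1]$ has a locally finite open cover of finite order in which each set $O$ has diameter less than $t_O=\inf\{t\mid(z,t)\in O\}$. A partition of unity maps $Z\times(0,1]$ to the nerve of this cover.

Send each vertex $O$ of the nerve to a point of $Z_0$ within $t_O$ of the projection of $O$ to $Z$. We extend this map by induction on dimension. Suppose that it is defined on the boundary of a simplex, and has an extension over the simplex with values in $Z_0$. Then we choose one whose image has diameter at most the infimum over all such extensions plus $t_O$, where $O$ is a vertex of the simplex.

We claim that for every $z\in Z$ and $\eta>0$ there is a neighbourhood of $(z,0)$ with the following property: every simplex having a vertex which meets this neighbourhood has been mapped, and its image lies in the $\eta$-ball around $z$. This is clear in dimension $0$. For the inductive step, let $U$ be the $\eta/4$-ball, and take $U'$ as in Lemma \ref{local}. For a small enough neighbourhood, the boundary of such a simplex is mapped into $U'\cap Z_0$. So there is an extension into $U\cap Z_0$. The chosen extension has diameter at most $\eta/2+t_O$, and so lies in the $\eta$-ball. As the nerve is finite-dimensional, the claim follows.

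Composing, we obtain a map $H'$ into $Z_0$ defined on $\{(z,t)\mid0<t\leq\epsilon(z)\}$, for some positive continuous function $\epsilon$. By the claim, it extends continuously by $H'(z,0)=z$. Put $H(z,t)=H'(z,t\epsilon(z))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The paths are the tracks of $H$. The homotopy $H$ preserves $GF(G)$, so $H(\cdot,1)$ is a homotopy inverse of the inclusion. Given $U$, take $U'$ as in Lemma \ref{local}. For a short time, $H$ moves a smaller neighbourhood within $U'$, and ends in $U'\cap GF(G)$, which contracts in $U$. So $SH(G)$ is locally contractible.

Now let $G$ be torsion-free. By tameness the sets $SH(M)$ partition $SH(G)$, and they are open by Proposition \ref{unknotted}. So each is preserved by $H$, and is homotopy equivalent to $\T(S)/\Mod_0(M)$. The space $\T(S)$ is contractible, the action is free and properly discontinuous, and $\Mod_0(M)$ is trivial when $\partial M$ is incompressible \cite{CMc}.
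\end{proof}

\end{document}
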